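\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsthm,amssymb}
\usepackage{tikz}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\epsilon}
\newcommand{\pr}{\partial}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\begin{abstract}
For every $m\geq 2$, we construct a unit-regular, cyclic, integral Brakke flow in $\R^3$ that starts from a smooth closed embedded surface, turns into a smooth convex surface of multiplicity $m$ in finite time, and disappears at a round point of multiplicity $m$. Thus the Multiplicity One Conjecture, which holds at the first singular time, fails for such flows at later times.
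\end{abstract}

\title{Mean curvature flow with higher multiplicity in finite time in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A surface has higher multiplicity when several of its sheets occupy the same place. Brakke's regularity theorem \cite{Bra78} applies only to sheets of density one, and much of the theory of mean curvature flow depends on knowing that no other sheets appear. A basic question is therefore whether a flow starting from a smooth closed embedded surface can ever acquire multiplicity.

In this paper, we show that it can, in finite time and along the whole surface. To continue a flow through singularities we use Brakke flows. We call a Brakke flow {\bf standard} if it is integral, unit-regular and cyclic (see Section \ref{SS:Brakke}). The last two conditions forbid the familiar pathologies of Brakke's definition: a smooth sheet of density one cannot suddenly vanish, and there are no triple junctions. This is the class of flows used in the theory of generic mean curvature flow \cite{CCMS}.

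\begin{thm}\label{thm:main}
For every integer $m\geq 2$, there is a standard Brakke flow in $\R^3$ that starts from a smooth, closed, connected, embedded surface of multiplicity $1$, and that after a finite time is a smooth convex surface of multiplicity $m$. It becomes extinct at a point where the tangent flow is the round sphere with multiplicity $m$.
\end{thm}

Ilmanen's Multiplicity One Conjecture \cite{Ilm95} states that the tangent flows of a mean curvature flow of closed embedded surfaces in $\R^3$ have multiplicity $1$. Bamler and Kleiner \cite{BK} proved it at the first singular time (see also \cite{SWX}). They also proved it at all times for the flows they call almost regular, which include the innermost and outermost flows. For an arbitrary standard Brakke flow, the conclusion was known up to and including the first time at which a singularity other than a sphere or a cylinder occurs. For a generic initial surface there is no such time \cite{CCMS}. Theorem \ref{thm:main} shows that after this time the conclusion is false. In particular, the hypothesis of almost regularity in \cite{BK} cannot be dropped.

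The closest earlier examples concern infinite time. Evans and Ilmanen \cite[Appendix E]{Ilm94} described a Brakke flow with smooth embedded initial data whose limit as $t\to\infty$ has higher density. Chen and Sun \cite{CS} constructed a smooth, connected, noncompact flow in $\R^3$ that converges to a plane with multiplicity $2$ as $t\to\infty$. These statements concern only the limit, and every time slice of the flow in \cite{CS} has multiplicity $1$. In another direction, Hoffman--Martin--White \cite{HMW} and Chen \cite{Che} recently showed that the genus can increase when a flow passes through a singularity.

The sphere plays no special role in our construction. Any closed flow can be approximated with any multiplicity.

\begin{thm}\label{thm:general}
Let $(S_t)_{t\in[0,t_1]}$ be a smooth mean curvature flow of closed, connected, embedded surfaces in $\R^3$, and let $m\geq 2$. There are standard Brakke flows $(\mu^i_t)_{t\geq -T_i}$, with $0<T_i\to 0$, that have the following properties.
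\begin{enumerate}
\item For $t\in[-T_i,0)$, $\mu^i$ is a smooth flow of closed, connected, embedded surfaces with multiplicity $1$. At time $0$ it has exactly one singular point, where the tangent flow is a smooth asymptotically conical self-shrinker with multiplicity $1$.
\item For $t\in[t_1/2,t_1]$ we have $\mu^i_t=m\,\cH^2\llcorner S^i_t$, where $S^i_t$ is a smooth mean curvature flow that converges smoothly to $S_t$ as $i\to\infty$.
\end{enumerate}
\end{thm}

\begin{coro}\label{coro:tangent}
For every $m\geq 2$, each of the plane, the sphere and the cylinder occurs with multiplicity $m$ as a tangent flow of a standard Brakke flow that starts from a smooth closed embedded surface in $\R^3$.
\end{coro}

These results concern what happens after a singularity. They say nothing about the first singular time in higher dimensions, where the conjecture remains open.

\subsection{Shape of the flow}

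The initial surface consists of $N=m+2$ nearly parallel copies of $S_0$, joined near one point by many tiny necks. At time $0$ the necks shrink into that point, and the $N$ sheets touch there like the nappes of a very flat cone. Afterwards, the $N$ sheets fuse into one sheet of multiplicity $m$. The fused region starts at the singular point and spreads over the whole surface (see Figure \ref{fig:shape}).

\begin{figure}[htbp]
\centering
\begin{tikzpicture}[scale=0.9]
\foreach \h in {-0.75,-0.25,0.25,0.75} {\draw (-2,\h)--(0,0)--(2,\h);}
\node at (0,-1.2) {$t=0$};
\begin{scope}[xshift=5cm]
\foreach \h in {-0.75,-0.25,0.25,0.75} {
\draw (0.9,0) .. controls (1,0.7*\h) .. (2,\h);
\draw (-0.9,0) .. controls (-1,0.7*\h) .. (-2,\h);}
\draw[line width=1.8pt] (-0.9,0)--(0.9,0);
\node at (0,-1.2) {small $t>0$};
\end{scope}
\begin{scope}[xshift=10cm]
\draw[line width=1.8pt] (-2,0)--(2,0);
\node at (0,-1.2) {later};
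\end{scope}
\end{tikzpicture}
\caption{A schematic cross-section for $m=2$. The thick sheet has multiplicity $2$.}
\label{fig:shape}
\end{figure}

As explained in \cite{CS}, two disjoint sheets are not expected to meet in finite time, because their separation is a positive solution of a heat equation. This reasoning does not apply here, since the $m$ layers of the fused sheet are never apart. Heuristically, the fused region is bounded by a curve on which $m+2$ sheets pull outward and only $m$ pull inward, so it grows quickly. We neither prove nor use any regularity of this curve, and we do not claim that the mass is continuous while the sheets fuse.

\subsection{Idea of the construction}

There are three steps.

The first step is to form the singularity. Shao and Zou \cite{SZ} constructed self-shrinkers with any number of nearly flat ends. Their preprint is the only recent result on which our proofs depend. We insert such a shrinker into a closed flow by a Wa\.zewski argument. This method is due to Lee and Zhao \cite{LZ}, following Stolarski \cite{Sto} (see also \cite{CLSZ}). We give a proof because we must prescribe the surface away from the singular point.

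The second step is to restart the flow. We number the $N+1$ regions between the sheets by $0,\dots,N$. We give the interface between regions $i$ and $j$ the weight $|i-j|$, with one exception: the interface between $0$ and $N$ has weight $N-2=m$. Ilmanen's elliptic regularization \cite{Ilm94}, which Schulze and White \cite{SW} used for clusters, applies to this weighted area. The weights are integers of the right parity, so the result is a standard Brakke flow. The exceptional interface is strictly cheaper than any stack of other interfaces that could replace it, and this keeps it from splitting.

In the third step, we insert a disk of the exceptional interface at the singular point and let its radius tend to $0$. We show that the disk spreads from each scale to the next, so that it survives in the limit. This is a variant of Brakke's expanding holes lemma, which Stuvard and Tonegawa \cite{ST} used in a similar way to start a flow from a flat singular point. A regularity theorem for the exceptional interface then shows that nothing else remains.

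\section{Preliminary}

We write $x=(x',x_3)\in\R^2\times\R$. Throughout, $m\geq 2$ is fixed and $N=m+2$. We also fix a smooth radial function $\phi\geq 0$, compactly supported in $B_1$, whose integral over a plane through the origin is $1$. We set $\phi_r(x)=r^{-2}\phi(x/r)$.

\subsection{Brakke flows}\label{SS:Brakke}

An integral Brakke flow is a family of Radon measures $\mu_t$ with two properties. For almost every $t$, $\mu_t$ is the weight of an integral varifold with generalized mean curvature $\vec H\in L^2_{\rm loc}$. For all $t'<t''$ and all compactly supported $C^1$ functions $\psi\geq 0$,
\[
\mu_{t''}(\psi)-\mu_{t'}(\psi)\leq\int_{t'}^{t''}\!\!\int\big(-\psi|\vec H|^2+\nabla\psi\cdot\vec H+\pr_t\psi\big)\,d\mu_t\,dt .
\]
We denote the spacetime support by $\spt\mu$. A measure has area ratios at most $\Lambda$ if every ball of radius $r$ has measure at most $\Lambda r^2$. For $X=(x,t)$, the Gaussian ratios are
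\[
\Theta(X,r)=\int(4\pi r^2)^{-1}e^{-|y-x|^2/4r^2}\,d\mu_{t-r^2}(y).
\]
They are nondecreasing in $r$ by Huisken's monotonicity formula \cite{Hui90,Ilm95}, and their limit as $r\to0$ is the Gaussian density $\Theta(X)$.

The flow is {\bf unit-regular} if it is smooth in a full spacetime neighborhood of every point with $\Theta(X)=1$. It is {\bf cyclic} if, for almost every $t$, the mod $2$ chain associated with $\mu_t$ has no boundary. We use the following standard facts.

\begin{enumerate}
\item[(B1)] If the initial measure has area ratios at most $\Lambda$, then all later ones have area ratios at most $C\Lambda$. After the initial time, $\Theta\geq1$ on $\spt\mu$, and each time slice of $\spt\mu$ has Lebesgue measure zero. These follow from monotonicity.
\item[(B2)] A sequence of integral Brakke flows with uniformly bounded area ratios has a subsequence with $\mu^i_t\to\mu_t$ for every $t$, where $\mu$ is an integral Brakke flow \cite[\S7]{Ilm94}. After the initial time, limits of points of $\spt\mu^i$ lie in $\spt\mu$. If the flows $\mu^i$ are unit-regular and cyclic, then so is $\mu$ \cite{SW,Whi09}.
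\item[(B3)] For $0\leq\psi\in C^2_c(\R^3)$, the function $\mu_t(\psi)-Ct$ is nonincreasing, where $C$ depends only on $\psi$ and the area ratios \cite[\S7]{Ilm94}. Hence, if the limit in (B2) is continuous in $t$, then $\mu^i_t(\psi)$ converges locally uniformly in $t$.
\item[(B4)] The set $\spt\mu_t$ lies within distance $2\sqrt t$ of $\spt\mu_0$. If $\mu_0$ is supported in a plane or in a smooth closed embedded surface $S_0$, then $\mu_t$ is supported in its smooth flow $S_t$ for as long as that exists. These follow from the avoidance principle \cite[\S10]{Ilm94}.
\item[(B5)] If integral Brakke flows converge to a smooth flow with multiplicity $1$ in an open subset of spacetime, then on each compact subset they are eventually smooth and converge smoothly \cite{Bra78,KT,Ton}.
\end{enumerate}

The next lemma says that, along a smooth surface, a deficit of mass spreads instantly.

\begin{lem}\label{lem:constancy}
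Let $S_t$ be a static plane or a smooth flow of closed, connected, embedded surfaces. Let $\mu_t$ be an integral Brakke flow with bounded area ratios that is supported in $S_t$. Suppose that
\[
\mu_{t_*}(\psi)<(k+1)\int_{S_{t_*}}\psi
\]
for some integer $k$, time $t_*$ and function $0\leq\psi\in C^2_c(\R^3)$. Then $\mu_t\leq k\,\cH^2\llcorner S_t$ for all $t>t_*$.
\end{lem}

\begin{proof}
For almost every $t$, we have $\mu_t=\theta\,\cH^2\llcorner S_t$ with $\theta$ integer valued. Testing the first variation with vector fields tangent to $S_t$ shows that $\theta\in W^{1,1}_{\rm loc}$. So $\theta$ is a constant $\theta(t)$.

By (B3), the strict inequality in the hypothesis persists for a short time. Thus $\theta(t)\leq k$ for almost every $t$ in some interval $(t_*,t')$. Applying (B3) to all test functions gives $\mu_t\leq k\,\cH^2\llcorner S_t$ for every $t\in(t_*,t']$. The hypothesis then holds at time $t'$ for a suitable $\psi$. So the maximal such interval reaches the end of the flow.
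\end{proof}

\subsection{Weighted partitions}

Define symmetric weights on $\{0,\dots,N\}$ by
\begin{equation}\label{eq:weights}
\sigma(0,N)=m,\qquad \sigma(i,j)=|i-j|\quad\text{for }\{i,j\}\neq\{0,N\}.
\end{equation}
This is the path metric on a cycle with $N$ edges of length $1$ and one edge of length $N-2$. So $\sigma$ satisfies the triangle inequality. Note also that $\sigma(i,j)\equiv i-j \pmod 2$.

A {\bf partition} of $\R^d$ is a function $u\in BV_{\rm loc}(\R^d;\{0,\dots,N\})$. Its energy measure is
\[
E(u)=\sum_{i<j}\sigma(i,j)\,\cH^{d-1}\llcorner\big(\pr^*\{u=i\}\cap\pr^*\{u=j\}\big).
\]
By the triangle inequality, $E$ is lower semicontinuous on open sets under $L^1_{\rm loc}$ convergence \cite{AB}. We call $\pr^*\{u=0\}\cap\pr^*\{u=N\}$ the {\bf exceptional interface}.

Let $Z=\{|x'|<1,\ |x_3|<1\}$, and let $Z^\pm=Z\cap\{\pm x_3>1/2\}$.

\begin{lem}\label{lem:lines}
Let $u$ be a partition of $\R^3$ with $u=0$ on $Z^+$, $u=N$ on $Z^-$, and $E(u)(Z)\leq(m+1)\pi$. Then the exceptional interface has positive area.
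\end{lem}

\begin{proof}
Suppose not. On almost every vertical segment in $Z$, the function $u$ passes from $N$ to $0$ by finitely many jumps, and none of them is between $0$ and $N$. Their weights add up to at least $N$. Integrating over the segments gives $E(u)(Z)\geq N\pi>(m+1)\pi$.
\end{proof}

\subsection{Self-shrinkers with many flat ends}

A surface $\Sigma$ is a self-shrinker if $\sqrt{-t}\,\Sigma$ is a mean curvature flow. The following surfaces are obtained by joining $N$ copies of a plane by a large number of small catenoidal necks.

\begin{thm}[Shao--Zou \cite{SZ}]\label{thm:SZ}
For every $N\geq2$ and $\delta>0$, there is a smooth, connected, properly embedded self-shrinker $\Sigma\subset\R^3$ with the following property. Outside a compact set, $\Sigma$ consists of $N$ disjoint graphs over the exterior of a disk in $\{x_3=0\}$, with gradients at most $\delta$.
\end{thm}

By the interior estimates of \cite{EH}, the flow $\sqrt{-t}\,\Sigma$ extends smoothly to $t=0$ away from the origin. Its final slice is a cone $\mathcal C$, the union of the graphs of $1$-homogeneous functions $c_1,\dots,c_N$ with $|\nabla c_j|\leq\delta$. The strong maximum principle gives $c_1<\dots<c_N$ away from the origin. Writing $\langle y\rangle=1+|y|$, we also get
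\begin{equation}\label{eq:decay}
|\nabla^kA_\Sigma|\leq C_k\langle y\rangle^{-1-k}.
\end{equation}

Let $\|\cdot\|$ and $(\cdot,\cdot)$ be the norm and inner product of $L^2(\Sigma,e^{-|y|^2/4})$, and set $\|f\|_1=\|f\|+\|\nabla f\|$. The linearized operator of the rescaled flow is
\[
L=\Delta-\tfrac12\,y\cdot\nabla+|A|^2+\tfrac12 .
\]
Ecker's inequality $\||y|f\|\leq C\|f\|_1$ \cite{Eck} and the boundedness of $A$ imply that $-L$ has discrete spectrum tending to $+\infty$. Testing with constants shows that its lowest eigenvalue is negative.

\section{Formation of the singularity}

From now on, $S$ is a closed, connected, embedded surface such that
\begin{equation}\label{eq:flatS}
S\cap B_4=\{x_3=0\}\cap B_4,\quad\text{with outer normal $e_3$ there.}
\end{equation}

\begin{prop}\label{prop:singularity}
There is $C_0=C_0(S,N)$ with the following property. For every sufficiently small $\delta>0$, there are $T\in(0,\delta)$ and a smooth mean curvature flow $(M_t)_{t\in[-T,0)}$ of closed, connected, embedded surfaces such that:
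\begin{enumerate}
\item $M_t/\sqrt{-t}$ converges locally smoothly, with multiplicity $1$, to the shrinker $\Sigma$ of Theorem \ref{thm:SZ} as $t\to0$.
\item Away from the origin, $M_t$ converges smoothly to the union $M_0$ of the normal graphs over $S$ of Lipschitz functions $w_1,\dots,w_N$. They satisfy $w_1<\dots<w_N$ on $S\setminus\{0\}$ and
\[
|w_j|+|\nabla w_j|\leq C_0\delta\ \text{ on }S,\qquad |w_j(x')|\leq2\delta|x'|\ \text{ on }S\cap\overline B_1 .
\]
\end{enumerate}
\end{prop}

\begin{proof}
Fix $\delta$ and $\Sigma$. The constants in this proof may depend on both. We will choose $\e$ small, and then $T$ small. We use the variables $y=x/\sqrt{-t}$ and $\tau=-\log(-t)$, and set $\tau_0=-\log T$.

\smallskip
\emph{Step 1: the initial surfaces.} Let $\chi$ be a cutoff function on $S$ that equals $1$ on $S\cap B_2$ and is supported in $S\cap B_3$. Let $M_*$ be the union of the normal graphs over $S$ of the functions $\chi c_j+(1-\chi)j\delta$. These graphs are smooth and disjoint away from the origin.

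Choose $\lambda>0$ that is not an eigenvalue of $-L$, and let $\lambda_-<\lambda<\lambda_+$ be the adjacent eigenvalues. Let $P$ be the orthogonal projection onto the eigenspaces with eigenvalue less than $\lambda$. For a function $f$, put $f^\perp=f-Pf$ and
\[
a(f)=\|Pf\|,\qquad b(f)=(-Lf^\perp,f^\perp)^{1/2}.
\]
Since $\lambda_+>0$, we have $\|f\|_1\leq C(a(f)+b(f))$. By approximating eigenfunctions, we find a finite-dimensional space $\mathcal E\subset C_c^\infty(\Sigma)$ that $P$ maps isomorphically onto the range of $P$, and on which $b\leq a/2$.

For $\psi\in\mathcal E$ with $a(\psi)\leq1$, we define a surface $M^\psi_{-T}$ as follows. Take the normal graph of $e^{-\lambda\tau_0}\psi$ over $\Sigma$, scale it by $\sqrt T$, and keep the part over $\{|x'|\leq3/2\}$. Over $\{3/2\leq|x'|\leq2\}$, use a fixed cutoff to interpolate between its $N$ ends and the graphs of the $c_j$. Then continue by $M_*$. For small $T$, this surface is closed, connected and embedded. Let $M^\psi_t$ be its mean curvature flow, considered for $t<0$ and while it is smooth.

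As $T\to0$, the initial surfaces have uniformly bounded area ratios and converge smoothly to $M_*$ away from the origin. By pseudolocality \cite[Theorem 1.5]{INS} and interior estimates \cite{EH},
\begin{equation}\label{eq:outer}
M^\psi_t\to M_*\ \text{ smoothly outside $B_{1/8}$ as $T\to0$, uniformly in $t$ and $\psi$.}
\end{equation}

\smallskip
\emph{Step 2: graphical control.} We say that $(G_\e)$ holds at time $\tau$ if there is a function $v$ on $\Sigma\cap B_{e^{\tau/2}}$ with
\[
\langle y\rangle^{-1}|v|+|\nabla v|+\langle y\rangle|\nabla^2v|\leq\e
\]
whose normal graph is contained in $M^\psi_t/\sqrt{-t}$ and contains the part of that surface in the ball of radius $\frac34e^{\tau/2}$. Let $\zeta$ be a cutoff function equal to $1$ on $[0,1/4]$ and to $0$ on $[1/2,\infty)$. Put $f=\zeta(|y|e^{-\tau/2})v$, and consider the condition
\begin{equation}\label{eq:box}
a(f)\leq e^{-\lambda\tau},\qquad b(f)\leq e^{-\lambda\tau}.
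\end{equation}
For small $T$, both $(G_\e)$ and \eqref{eq:box} hold at time $\tau_0$, where $f=e^{-\lambda\tau_0}\psi$.

\smallskip
\noindent\textbf{Claim.} If $T$ is small, and $(G_\e)$ and \eqref{eq:box} hold on $[\tau_0,\tau_1]$, then $(G_{\e/2})$ holds on $[\tau_0,\tau_1]$.

\noindent\emph{Proof.} At points with $|x|\geq1/4$ this follows from \eqref{eq:outer}, since both $M^\psi_t$ and $\sqrt{-t}\,\Sigma$ are close to $\mathcal C$ there. Suppose that it fails at points $(x_i,t_i)$ with $|x_i|\leq1/4$, for flows with $T_i\to0$. Rescale parabolically about $(0,0)$ by $r_i=\max\{|x_i|,\sqrt{-t_i}\}$, and consider the rescaled time intervals
\[
\big[\max\{-2,-T_i/r_i^2\},\ t_i/r_i^2\big].
\]
By $(G_\e)$, interior estimates and the form of the initial data, all derivatives of the curvature are uniformly bounded near $x_i/r_i$ on these intervals. So a subsequence converges smoothly there, up to the endpoints of the intervals.

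At negative times the limit is $\sqrt{-t}\,\Sigma$, because $\|f\|\leq Ce^{-\lambda\tau}\to0$. If the limiting interval contains $0$, then the limit at time $0$ is $\mathcal C$. This follows by continuity in time or, if the interval is $\{0\}$, from the choice of initial data. Thus the scale-invariant quantity in $(G_\e)$ tends to $0$ at $(x_i,t_i)$, a contradiction. \hfill\qed

\smallskip
Together, $(G_\e)$ and \eqref{eq:outer} bound the curvature of the whole surface at each $t<0$. So the Claim shows that the flow stays smooth and satisfies $(G_\e)$ for as long as \eqref{eq:box} holds, and for a short time afterwards.

\smallskip
\emph{Step 3: the choice of $\psi$.} The equation for a normal graph under the rescaled flow is $\pr_\tau v=Lv+Q$, where
\[
|Q|\leq C\Big((|v||A|+|\nabla v|^2)|\nabla^2v|+|v|^2|A|^3+|\nabla v|^2|A|+(|\nabla A|+|y||A|)|v||\nabla v|\Big).
\]
By \eqref{eq:decay} and $(G_\e)$, this gives $|Q|\leq C\e(|v|+|\nabla v|)$. The terms produced by the cutoff have polynomial size and are supported in $\{|y|\geq e^{\tau/2}/4\}$. Hence, while \eqref{eq:box} holds, $R=\pr_\tau f-Lf$ satisfies
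\[
\|R\|\leq C\e\|f\|_1+Ce^{-ce^\tau}\leq C\e\,e^{-\lambda\tau}
\]
for small $T$. We also have $\|Lf^\perp\|\geq\lambda_+^{1/2}b$ and
\[
\tfrac12(a^2)'\geq-\lambda_-a^2-a\|R\|,\qquad
\tfrac12(b^2)'\leq-\|Lf^\perp\|\big(\|Lf^\perp\|-\|R\|\big).
\]
So if $\e$ is small, then $e^{\lambda\tau}a$ has positive derivative whenever it equals $1$, and $e^{\lambda\tau}b$ has negative derivative whenever it equals $1$. Thus \eqref{eq:box} can fail only through $e^{\lambda\tau}a$ crossing $1$, and this crossing is transversal.

Suppose that the crossing occurs for every $\psi$, at a time $\tau(\psi)$. Then $\tau(\psi)$ is continuous in $\psi$, and equals $\tau_0$ when $a(\psi)=1$. The map
\[
\psi\mapsto(P|_{\mathcal E})^{-1}\big(e^{\lambda\tau(\psi)}Pf(\tau(\psi))\big)
\]
then retracts the closed unit ball of $(\mathcal E,a)$ onto its boundary, which is impossible.

Hence, for some $\psi$, both \eqref{eq:box} and $(G_\e)$ hold for all $\tau\geq\tau_0$. This gives (1). By $(G_\e)$, \eqref{eq:outer} and interior estimates, $M^\psi_t$ converges smoothly away from the origin as $t\to0$. In $B_{1/2}$, the limit is a normal graph over $\mathcal C$ with height at most $\e|x|$ and gradient at most $\e$. Outside $B_{1/4}$, it is as close to $M_*$ as we wish. This gives (2), once $\e$ is small compared with $\delta$ and with the angles between the nappes of $\mathcal C$.
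\end{proof}

\section{Flows of partitions}

We now study Brakke flows that remember the labels of the regions they separate.

\begin{definition}
A {\bf marked flow} on an open time interval $I$ consists of an integral Brakke flow $\mu$ in $\R^3$ with bounded area ratios and a locally constant function
\[
u:(\R^3\times I)\setminus\spt\mu\to\{0,\dots,N\}
\]
such that, for every $t\in I$, the function $u_t=u(\cdot,t)$ is a partition with $E(u_t)\leq\mu_t$.
\end{definition}

By (B1), $u_t$ is defined almost everywhere. A sequence of marked flows with uniformly bounded area ratios has a subsequence that converges to a marked flow. Indeed, take a limit $\mu$ by (B2). On each compact connected set disjoint from $\spt\mu$, the functions $u^i$ are eventually defined and constant. So a further subsequence converges to a locally constant function $u$ off $\spt\mu$. Then $u^i_t\to u_t$ almost everywhere, and lower semicontinuity gives $E(u_t)\leq\mu_t$.

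\subsection{Existence}

\begin{prop}\label{prop:existence}
Let $u_0$ be a compactly supported partition of $\R^3$ such that $\mu_0=E(u_0)$ has bounded area ratios. Then there is a marked flow $(\mu,u)$ on $(0,\infty)$ such that $\mu$ is standard, $\mu_t\to\mu_0$ as $t\to0$, and
\begin{equation}\label{eq:labels}
u(x,t)=u_0(x)\quad\text{whenever }\dist(x,\spt\mu_0)>2\sqrt t .
\end{equation}
\end{prop}

\begin{proof}
We follow Ilmanen's elliptic regularization \cite{Ilm94}. Let $E_0=\mu_0(\R^3)$. Write points of $\R^4$ as $(x,z)$, and let $e$ be the unit vector in the $z$ direction. For $\e>0$, we minimize
\[
I_\e(v)=\frac1\e\int_{\{z\geq0\}}\exp(-z/\e)\,dE(v)
\]
among partitions $v$ of $\R^4$ that equal $u_0(x)$ for $z<0$ and vanish for large $|x|$.

Let $K$ be a closed ball whose interior contains the support of $u_0$. Setting $v=0$ outside $K\times\R$ does not increase $I_\e$. This follows from the triangle inequality along the rays normal to $\pr K\times\R$ and the convexity of $K$. So a minimizer $v$ exists and vanishes outside $K\times\R$. Comparison with the product partition gives $I_\e(v)\leq E_0$.

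In $\{z>0\}$, the measure $E(v)$ is the weight of an integral varifold $V$, because the weights \eqref{eq:weights} are integers. Minimality gives $\vec H=-e^\perp/\e$. So the translates $V-(t/\e)e$ form an integral Brakke flow in $\{z>-t/\e\}$. It is unit-regular by Allard's theorem. It is cyclic, because by the parity of $\sigma$ the mod $2$ chain of $V$ is the boundary of the set where $v$ is odd.

Let $\alpha$ and $\beta$ be the push-forwards of $|e^\top|^2E(v)$ and $|e^\perp|^2E(v)$ to the half-line $\{z>0\}$. Testing the first variation with vector fields $\xi(z)e$ gives $\alpha'=-\beta/\e$. So $\alpha$ has a nonincreasing density $g$, and
\[
g(0^+)=\frac1\e\int_0^\infty\exp(-z/\e)\,d(\alpha+\beta)\leq E_0 .
\]
Therefore, for $0\leq z'<z''$,
\begin{equation}\label{eq:massbounds}
E(v)(\{z'<z<z''\})\leq(z''-z'+\e)E_0,\qquad\int_{\{z>0\}}|e^\perp|^2\,dE(v)\leq\e E_0 .
\end{equation}
Also $E(v)(\{z=0\})\leq\e E_0$.

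Set $u^\e_t(x)=v(x,t/\e)$. By \eqref{eq:massbounds} and the Cauchy--Schwarz inequality,
\[
\|u^\e_t-u^\e_{t'}\|_{L^1}\leq C(|t-t'|+\e^2)^{1/2},\qquad\|u^\e_t-u_0\|_{L^1}\leq C(t+\e^2)^{1/2}+C\e .
\]
The functions $u^\e$ are also locally bounded in $BV$ on spacetime. So along a sequence $\e\to0$, they converge in $L^1$, locally uniformly in $t$, to an $L^1$-continuous family of partitions $u_t$ starting at $u_0$.

By \eqref{eq:massbounds} and the local version of (B2), a subsequence of the translating flows converges to a standard Brakke flow in $\R^4$ for $t>0$. A translation by $z$ acts on the translating flow as a time shift of size $\e z$. As in \cite[\S8]{Ilm94}, it follows that, except at countably many times, the limit is $\mu_t\times dz$ for an integral Brakke flow $\mu_t$ in $\R^3$. We take $\mu_t$ to be left continuous. It is standard, and $\mu_t(\R^3)\leq E_0$ by \eqref{eq:massbounds}.

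Since $v(x,z+t/\e)\to u_t(x)$ in $L^1_{\rm loc}(\R^4)$, lower semicontinuity gives $E(u_t)\leq\mu_t$ at the other times. By the continuity of $u_t$, this holds at all $t>0$. Now let $t\to0$. Every limit of $\mu_t$ is at least $\mu_0$ and has total mass at most $E_0$, so $\mu_t\to\mu_0$. The area ratios are then bounded by (B1).

In a spacetime box disjoint from $\spt\mu$, each $u_t$ is constant, because $E(u_t)$ vanishes there. The constant does not depend on $t$, by continuity. So $(\mu,u)$ is a marked flow, and \eqref{eq:labels} follows from (B4).
\end{proof}

\subsection{Regularity of the exceptional interface}

Brakke's theorem gives no information about a flow that is close to a surface of multiplicity $m$. We will show that the labels supply what is missing.

\begin{definition}
A marked flow is {\bf flat at $(X,r)$} if the following holds after we translate $X$ to the spacetime origin, rescale parabolically so that $r$ becomes $1$, and apply some rotation. For all $t\in(-2,-1)$, we have $\mu_t(Z)\leq(m+1)\pi$ and $\mu_t(Z^\pm)=0$, with $u_t=0$ on $Z^+$ and $u_t=N$ on $Z^-$.
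\end{definition}

This condition passes to limits of marked flows.

\begin{lem}\label{lem:rigidity}
Let $(\mu,u)$ be a marked flow on $\R$ whose Gaussian ratios are all at most $m$. Suppose that it is flat at $(0,1)$. Then there is a plane $\Pi$ such that $\mu_t=m\,\cH^2\llcorner\Pi$ for all $t$, and $u$ takes the values $0$ and $N$ on the two sides of $\Pi$.
\end{lem}

\begin{proof}
Fix $t_0\in(-2,-1)$. By Lemma \ref{lem:lines}, the exceptional interface of $u_{t_0}$ has positive area. At almost every point $x$ of it, $E(u_{t_0})$ has a tangent plane of multiplicity $m$. Since $\mu_{t_0}\geq E(u_{t_0})$, we get
\[
\liminf_{\rho\to0}\Theta\big((x,t_0+\rho^2),\rho\big)\geq m .
\]
Monotonicity then gives $\Theta((x,t_0),r)\geq m$ for all $r>0$, so equality holds. By the monotonicity formula,
\begin{equation}\label{eq:selfsimilar}
\vec H(y)+\frac{(y-x)^\perp}{2(t_0-t)}=0\qquad\text{for $\mu_t$-a.e.\ $y$ and a.e.\ $t<t_0$.}
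\end{equation}

Choose three such points $x$ that are not collinear. Let $\Pi$ be the plane through them, with unit normal $n$. Subtracting the equations \eqref{eq:selfsimilar} for these points shows that the tangent planes of $\mu_t$ are almost everywhere parallel to $\Pi$. Testing the first variation with multiples of $n$ gives $\vec H\cdot n=0$. Then \eqref{eq:selfsimilar} gives $(y-x)\cdot n=0$. So $\mu_t$ is supported in $\Pi$ for almost every $t<t_0$, and hence for all $t$ by (B4).

The bound on the Gaussian ratios now gives $\mu_t\leq m\,\cH^2\llcorner\Pi$. The function $u$ is constant on each side of $\Pi\times\R$. Its two values are $0$ and $N$, because the exceptional interface is nonempty at time $t_0$. Hence $\mu_t\geq E(u_t)=m\,\cH^2\llcorner\Pi$.
\end{proof}

\begin{prop}\label{prop:regularity}
Let $(S_t)_{t\in I}$ be a smooth flow of closed, connected, embedded surfaces on an open interval. Let $(\mu^i,u^i)$ be marked flows on $I$ with uniformly bounded supports and area ratios. Suppose that they converge to $(\mu,u)$, where $\mu_t=m\,\cH^2\llcorner S_t$, $u=0$ outside $S_t$, and $u=N$ inside $S_t$. Then, on each compact subinterval and for large $i$, we have $\mu^i_t=m\,\cH^2\llcorner S^i_t$, where $S^i_t$ is a smooth flow converging smoothly to $S_t$.
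\end{prop}

\begin{proof}
Let $J\subset I$ be a compact interval. Given $\eta>0$, the Gaussian ratios of $\mu$ at some small fixed scale, centered at times near $J$, are at most $m+\eta/2$. For large $i$, those of $\mu^i$ are at most $m+\eta$ at this scale, and hence at all smaller scales. Consequently, suppose that we blow up $\mu^i$ about points with times in $J$, at scales $r_i\to0$, while $i\to\infty$. Then every limit is a marked flow on $\R$ whose Gaussian ratios are at most $m$.

\smallskip
\noindent\textbf{Claim.} There are $r_0>0$ and $i_0$ with the following property. Let $i\geq i_0$, $r\leq r_0$, and $X=(x,t)\in\spt\mu^i$ with $t\in J$. If $(\mu^i,u^i)$ is flat at $(X,r)$, then it is flat at $(X,r/2)$, and
\begin{equation}\label{eq:density}
\big|\mu^i_t(\phi_r(\cdot-x))-m\big|\leq\tfrac12 .
\end{equation}

\noindent\emph{Proof.} Otherwise there are counterexamples with $i\to\infty$ and $r\to0$. Blow them up at $(X,r)$. By Lemma \ref{lem:rigidity}, a subsequence converges to a static plane of multiplicity $m$ with labels $0$ and $N$ on its sides. This plane contains the origin, by (B2). The supports converge by (B2), and the masses converge locally uniformly in time by (B3). So both conclusions hold far along the subsequence, a contradiction. \hfill\qed

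\smallskip
Fix $r_1\leq r_0$ so small that $S_t$ is very close to a static plane at scale $r_1$ about each of its points with time in $J$. By (B2) and (B3), for large $i$ the flow $(\mu^i,u^i)$ is flat at $(X,r_1)$ for every $X\in\spt\mu^i$ with time in $J$. By the Claim and induction, \eqref{eq:density} holds for all $r=2^{-k}r_1$.

Let $k\to\infty$. The multiplicity of $\mu^i_t$ is an integer almost everywhere for almost every $t\in J$, so it equals $m$. Thus $\mu^i/m$ is an integral Brakke flow on $J$, and it converges to $S_t$ with multiplicity $1$. Since $J$ is arbitrary, (B5) completes the proof.
\end{proof}

\section{Passing to the limit}

The last ingredient carries a deficit of mass from one scale to the next. The mass bound is the same in its hypothesis and its conclusion, so it can be iterated indefinitely.

\begin{lem}\label{lem:hole}
For every $\Lambda$ there is $\delta_0\in(0,1)$ with the following property. Let $(\mu_t)_{t\in[0,4]}$ be an integral Brakke flow with area ratios at most $\Lambda$, such that
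\[
\spt\mu_0\cap B_{1/\delta_0}\subset\{|x_3|\leq\delta_0\}.
\]
If $\mu_0(\phi_1)\leq m+\frac12$ or $\mu_1(\phi_1)\leq m+\frac12$, then $\mu_4(\phi_2)\leq m+\frac12$.
\end{lem}

\begin{proof}
Otherwise, take a limit $\mu$ of counterexamples with $\delta_0\to0$. Its initial measure is supported in $\{x_3=0\}$, and so is every $\mu_t$ by (B4). We have $\mu_{t_*}(\phi_1)\leq m+\frac12$ for $t_*=0$ or $t_*=1$. Lemma \ref{lem:constancy} gives $\mu_4(\phi_2)\leq m$. But $\mu_4(\phi_2)\geq m+\frac12$ by the choice of the sequence.
\end{proof}

We can now prove the main results.

\begin{proof}[Proof of Theorem \ref{thm:general}]
Extend $S_t$ to a time $t_2>t_1$. By flattening $S_0$ in smaller and smaller balls about one point, we get surfaces of uniformly bounded curvature that converge to $S_0$ in $C^1$. Their flows converge smoothly to $S_t$ at positive times. So, by a diagonal argument, a rigid motion and a dilation, we may assume that $S=S_0$ satisfies \eqref{eq:flatS}.

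For small $\delta$, let $(M_t)_{t\in[-T,0]}$ be given by Proposition \ref{prop:singularity}. The $N$ sheets of $M_0$ are nested. Let $u_0(x)$ be the number of sheets that enclose $x$. Then $E(u_0)=\cH^2\llcorner M_0$.

\smallskip
\emph{Step 1: inserting a disk.} For $0<s<1/2$, define $u^s_0$ by changing $u_0$ in the cylinder $\{|x'|<s,\ |x_3|<1\}$. There we let it be $0$ for $x_3>0$ and $N$ for $x_3<0$. The measure $E(u^s_0)$ has three parts:
\begin{itemize}
\item the part of $M_0$ outside the cylinder, with multiplicity $1$;
\item the disk $\{|x'|<s,\ x_3=0\}$, with multiplicity $m$;
\item a wall contained in $\{|x'|=s,\ |x_3|\leq2\delta s\}$, with multiplicity at most $N$.
\end{itemize}
In particular,
\begin{equation}\label{eq:initial}
E(u^s_0)(\phi_s)=m,\qquad\spt E(u^s_0)\cap B_1\subset\{|x_3|\leq2\delta|x'|\},
\end{equation}
and $E(u^s_0)\to\cH^2\llcorner M_0$ as $s\to0$.

Let $(\mu^s,u^s)$ be the marked flow from $u^s_0$ given by Proposition \ref{prop:existence}. By Proposition \ref{prop:singularity}(2) and (B1), its area ratios are bounded by a constant $\Lambda=\Lambda(S,N)$, independent of $s$ and $\delta$. Let $\delta_0$ be given by Lemma \ref{lem:hole}. Since $\int_{S_{r^2}}\phi_r\to1$ as $r\to0$, we can fix $r_*\leq\delta_0$, independent of $\delta$, with
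\begin{equation}\label{eq:rstar}
r_*^2<\frac{t_1}4,\qquad(m+1)\int_{S_{r_*^2}}\phi_{r_*}>m+\frac12 .
\end{equation}
From now on, assume that $2\delta\leq\delta_0^2$.

\smallskip
\emph{Step 2: the limit $s\to0$.} Take $s=2^{-k}r_*$ with $k\geq1$. For every $r\leq r_*$, \eqref{eq:initial} gives
\[
\spt\mu^s_0\cap B_{r/\delta_0}\subset\{|x_3|\leq\delta_0r\}.
\]
So the flatness hypothesis of Lemma \ref{lem:hole} holds after parabolic rescaling by $r$. We apply that lemma first with $r=s$, using $\mu^s_0(\phi_s)=m$, and then successively with $r=2s,4s,\dots,r_*/2$. This yields
\begin{equation}\label{eq:deficit}
\mu^s_{r_*^2}(\phi_{r_*})\leq m+\tfrac12 .
\end{equation}

Let $k\to\infty$ along a subsequence. We obtain an integral Brakke flow $(\mu^\delta_t)_{t\geq0}$ with $\mu^\delta_0=\cH^2\llcorner M_0$, which is standard and marked by a function $u^\delta$ for $t>0$. It satisfies \eqref{eq:deficit}, and
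\begin{equation}\label{eq:labels2}
u^\delta(x,t)=u_0(x)\quad\text{whenever }\dist(x,M_0)>2\sqrt t .
\end{equation}

\smallskip
\emph{Step 3: joining the two flows.} For $t\in[-T,0)$, set $\mu^\delta_t=\cH^2\llcorner M_t$. These measures converge to $\mu^\delta_0$ as $t\to0$. So $(\mu^\delta_t)_{t\geq-T}$ is a cyclic integral Brakke flow. It remains to check unit-regularity at time $0$.

At the origin, the Gaussian density is that of $\Sigma$, which is larger than $1$. Let $x\in M_0\setminus\{0\}$, and take any limit of parabolic dilations about $(x,0)$. For $t\leq0$, it is the tangent plane of $M_0$ with multiplicity $1$. For $t>0$, it is supported in that plane by (B4), and its multiplicity is at most $1$ by Lemma \ref{lem:constancy}. By \eqref{eq:labels2}, the limiting labels on the two sides of the plane differ, so its multiplicity is at least $1$. By (B5), the flow is smooth near $(x,0)$. Thus $\mu^\delta$ is standard and has property (1).

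\smallskip
\emph{Step 4: the limit $\delta\to0$.} Along a sequence $\delta_i\to0$, the flows $(\mu^{\delta_i}_t)_{t\geq0}$ converge to a flow $\mu$, marked by a function $u$ for $t>0$. The supports are uniformly bounded, and $\mu_0$ is supported in $S$. By (B4), $\mu_t$ is supported in $S_t$ for $t\leq t_2$.

The inequality \eqref{eq:deficit} passes to the limit. So \eqref{eq:rstar} and Lemma \ref{lem:constancy} give
\[
\mu_t\leq m\,\cH^2\llcorner S_t\qquad\text{for }t\in(r_*^2,t_2).
\]
On the other hand, $u$ is constant on each side of the spacetime track of $S_t$. By \eqref{eq:labels2}, it equals $0$ outside and $N$ inside. Hence $\mu_t\geq E(u_t)=m\,\cH^2\llcorner S_t$, and equality holds for $t\in(r_*^2,t_2)$.

Proposition \ref{prop:regularity}, applied on this interval, now gives property (2) for $\mu^i=\mu^{\delta_i}$ and all large $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{coro:tangent}]
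Apply Theorem \ref{thm:general} and fix a large $i$. After time $t_1$, replace $\mu^i$ by $m$ times a standard Brakke flow starting from $S^i_{t_1}$. The result is again standard, and it agrees with $m$ times the smooth flow of $S^i_{t_1}$ for as long as that exists. At each point of $S^i_t$ with $t\in(t_1/2,t_1)$, the tangent flow is a plane with multiplicity $m$.

If $S_0$ is a round sphere, then $S^i_{t_1}$ is strictly convex. By Huisken's theorem \cite{Hui84}, it stays convex and shrinks to a round point. This proves Theorem \ref{thm:main}.

If $S_0$ is a strictly mean convex torus, then so is $S^i_{t_1}$. The tangent flows at its first singular time are spheres or cylinders of multiplicity $1$ \cite{Whi03}. They cannot be spheres, because the surface is a connected torus. So our flow has a cylinder of multiplicity $m$ as a tangent flow.
\end{proof}

\end{document}
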